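\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathfrak{S}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}[lem]{Proposition}

\title{\bf The inhomogeneous Duffin--Schaeffer and Catlin problems for Hausdorff measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The inhomogeneous Duffin--Schaeffer conjecture predicts a zero-one law for the inequality $|qx-p-\gamma|<\psi(q)$ in coprime integers, for arbitrary $\psi$. It was recently disproved for non-zero rational $\gamma$ and for some Liouville numbers, and it is open for non-Liouville irrationals. We settle its version for $s$-dimensional Hausdorff measure, for every $0<s<1$ and every $\gamma$: this version holds if and only if $\gamma=0$, or $\lVert b\gamma\rVert\geq\exp(-b^A)$ for some $A$ and all $b\geq2$. The same Diophantine condition characterises the shifts for which monotonicity can be removed from the inhomogeneous Jarn\'ik Theorem. Moreover, for all $\gamma$ and $\psi$ we determine the Hausdorff $s$-measure of the set of inhomogeneously $\psi$-approximable numbers by an explicit series of Catlin type, and we prove the Hausdorff measure form of a dichotomy proposed by Chow and Technau. The proofs rest on an elementary second moment estimate and do not use mass transference.
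\end{abstract}

\section{Introduction and statement of results}

\subsection*{Results of Jarn\'ik and Duffin--Schaeffer type}

Given $\gamma\in\R$ and $\psi:\N\to[0,\infty)$, a basic task in metric Diophantine approximation is to find the size of
\[
W(\psi,\gamma):=\{x\in[0,1): |qx-p-\gamma|<\psi(q)\text{ for infinitely many }(p,q)\in\Z\times\N\}.
\]
For non-increasing $\psi$ the answer is classical. By Khintchine's Theorem and its inhomogeneous extension due to Sz\"usz \cite{szusz} and Schmidt \cite{schmidt}, the Lebesgue measure of $W(\psi,\gamma)$ is $0$ if $\sum\psi(q)$ converges, and $1$ otherwise. The corresponding law for the Hausdorff measures $\cH^s$ goes back to Jarn\'ik \cite{jarnik} for $\gamma=0$ and to Bugeaud \cite{bugeaud} in general; see \cite[Theorem 6.1]{brv} for the following form.

\medskip
\noindent{\bf Inhomogeneous Jarn\'ik Theorem.} {\it Let $\gamma\in\R$, $0<s<1$ and $f(t)=t^s$. If $\psi$ is \textbf{non-increasing}, then}
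\begin{equation}\label{J}
\cH^f(W(\psi,\gamma))=\begin{cases}0&\text{if }\sum_{q\in\N}q\,f\big(\psi(q)/q\big)<\infty,\\[1mm]
\infty&\text{if }\sum_{q\in\N}q\,f\big(\psi(q)/q\big)=\infty.\end{cases}
\end{equation}

Monotonicity cannot be dropped from the Lebesgue measure statement for any shift. This was shown by Duffin and Schaeffer \cite{ds} for $\gamma=0$ and by Ram\'irez \cite{ramirez} for all $\gamma$; see also \cite{chpr}. One therefore considers the subset $W'(\psi,\gamma)$ defined by the additional requirement $\gcd(p,q)=1$. Koukoulopoulos and Maynard \cite{km} proved the Duffin--Schaeffer conjecture, which states that $W'(\psi,0)$ has full measure whenever $\sum\varphi(q)\psi(q)/q$ diverges. Beresnevich and Velani \cite{bv} had formulated the version of this conjecture for Hausdorff measures, and had reduced it to the original one by their mass transference principle. The inhomogeneous Duffin--Schaeffer conjecture, proposed in \cite{ramirez}, makes the same prediction for $W'(\psi,\gamma)$. Its Hausdorff measure form is the following.

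\medskip
\noindent{\bf Inhomogeneous Duffin--Schaeffer conjecture for Hausdorff measures.} {\it Let $\gamma\in\R$, $0<s<1$ and $f(t)=t^s$. Then for every $\psi:\N\to[0,\infty)$,}
\begin{equation}\label{DS}
\cH^f(W'(\psi,\gamma))=\begin{cases}0&\text{if }\sum_{q\in\N}\varphi(q)f\big(\psi(q)/q\big)<\infty,\\[1mm]
\infty&\text{if }\sum_{q\in\N}\varphi(q)f\big(\psi(q)/q\big)=\infty.\end{cases}
\end{equation}

The analogue for simultaneous approximation in dimension at least $3$ was proved by Hauke and Ram\'irez \cite{hr}. On the line, Yu \cite{yu_fourier} determined the Hausdorff dimension of $W(\psi,\gamma)$ and $W'(\psi,\gamma)$, which leaves open the measure at the critical exponent. Very recently, Hauke-Treuer, Maynard and Pollington \cite{hmp} and He and Liao \cite{hl} disproved the Lebesgue measure conjecture for all non-zero rationals and for certain Liouville numbers. The authors of \cite{hmp} note that the non-Liouville case is wide open, and that it is unclear whether the Diophantine properties of $\gamma$ play a decisive role.

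In the positive direction, the \emph{weak} inhomogeneous conjecture, in which $W'$ is replaced by $W$, was proved for rational $\gamma$ by Beresnevich, Hauke and Velani \cite{bhv} and for all $\gamma$ in the preprint \cite{openai}. By mass transference, this gives $\cH^f(W(\psi,\gamma))=\infty$ when the series in \eqref{DS} diverges. It gives no information on $W'(\psi,\gamma)$, nor on $W(\psi,\gamma)$ when the series in \eqref{J} diverges and the one in \eqref{DS} converges. To our knowledge, there was no $\gamma\neq0$ for which either \eqref{J} or \eqref{DS} was known to hold for all $\psi$.

\medskip
We decide both questions for every $\gamma$. It costs nothing to work with more general dimension functions. We call a continuous non-decreasing function $f:[0,\infty)\to[0,\infty)$ \emph{admissible with exponent $s\in(0,1)$} if $f(t)/t$ is non-increasing and there are $s_0>0$ and $t_0\in(0,1/2)$ such that
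\begin{equation}\label{admissible}
t^{s}\leq f(t)\leq t^{s_0}\qquad(0\leq t\leq t_0).
\end{equation}
Thus $t^s$ is admissible for every $0<s<1$. Writing $\lVert\cdot\rVert$ for the distance to the nearest integer, we put
\[
\cD:=\left\{\gamma\in\R:\text{ there is }A\geq1\text{ such that }\lVert b\gamma\rVert\geq\exp(-b^A)\text{ for all integers }b\geq2\right\}.
\]

\begin{thm}\label{thm_ds}
Let $f$ be admissible and $\gamma\in\R$. Then \eqref{DS} holds for every $\psi:\N\to[0,\infty)$ if and only if $\gamma\in\cD\cup\{0\}$.
\end{thm}

\begin{thm}\label{thm_jarnik}
Let $f$ be admissible and $\gamma\in\R$. Then \eqref{J} holds for every $\psi:\N\to[0,\infty)$ if and only if $\gamma\in\cD$.
\end{thm}

The set $\cD$ contains every non-Liouville irrational, such as $\sqrt2$, $e$ and $\pi$, as well as many Liouville numbers. For these shifts, monotonicity is needed in Khintchine's Theorem but not in Jarn\'ik's.

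\subsection*{A criterion for arbitrary shifts}

For $\gamma\notin\cD$, Theorem \ref{thm_jarnik} raises the question of which series should replace the one in \eqref{J}. When $\gamma=0$, the answer follows from Catlin's conjecture \cite{catlin}, proved in \cite{km}, and mass transference: it is
\begin{equation}\label{catlin}
\sum_{n\in\N}\varphi(n)\sup_{k\in\N}f\Big(\frac{\psi(kn)}{kn}\Big).
\end{equation}
We give such a series for every $\gamma$. Let $a_j/b_j$, $j\geq0$, be the convergents of $\gamma$, with the convention that $b_{j+1}=\infty$ if $\gamma=a_j/b_j$. Given $\eta>0$, we partition $\N$ into the ranges
\[
\cQ_j:=\{q\in\N: b_j\leq q^{\eta}<b_{j+1}\}.
\]
With $\theta_j:=\gamma-a_j/b_j$, we define for $n\in\N$ and a reduced residue class $c$ modulo $b_j$ the set
\[
K_j(n,c):=\bigcup_{\substack{k\equiv c\ (\mathrm{mod}\ b_j)\\ kn\in\cQ_j}}I_j(kn)\subseteq\R,\qquad\text{where}\quad I_j(q):=\Big(\frac{\theta_j-\psi(q)}{q},\frac{\theta_j+\psi(q)}{q}\Big).
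\]
Let $\cH^f_\infty(K)$ denote the Hausdorff content of $K$, that is, the infimum of $\sum_if(|J_i|)$ over all countable covers of $K$ by intervals $J_i$. For a finite union of intervals, this is a minimum over the finitely many ways of grouping consecutive components. Our series is
\[
\cS:=\sum_{j}\sum_{n\in\N}\frac{\varphi(b_jn)}{\varphi(b_j)}\sum_{\substack{c\ (\mathrm{mod}\ b_j)\\ \gcd(c,b_j)=1}}\cH^f_\infty\big(K_j(n,c)\big).
\]

\begin{thm}\label{thm_catlin}
Let $f$ be admissible with exponent $s$ and let $0<\eta\leq(1-s)/4$. Then for every $\gamma\in\R$ and every $\psi:\N\to[0,\infty)$,
\[
\cH^f(W(\psi,\gamma))=\begin{cases}0&\text{if }\cS<\infty,\\ \infty&\text{if }\cS=\infty.\end{cases}
\]
\end{thm}

For $\gamma=0$ there is only one range, the intervals $I_0(q)$ are concentric, and $\cS$ agrees with \eqref{catlin} up to a factor of at most $2$.

The ranges $\cQ_j$ are those of Chow and Technau \cite{ct}, who call a pair $(p,q)$ with $q\in\cQ_j$ \emph{$(\gamma,\eta)$-shift-reduced} if $\gcd(b_jp+a_j,q)=1$. Let $\varphi_{\gamma,\eta}(q)$ be the number of such $p$ modulo $q$, and define $W_\eta(\psi,\gamma)$ like $W(\psi,\gamma)$, but with shift-reduced pairs only. Chow and Technau asked whether these sets satisfy a Duffin--Schaeffer dichotomy for Lebesgue measure, for some $\eta$. For rational $\gamma$ this follows from \cite[Theorem 14]{bhv}. We obtain the Hausdorff measure version for all shifts.

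\begin{thm}\label{thm_shift}
Under the assumptions of Theorem \ref{thm_catlin},
\[
\cH^f(W_\eta(\psi,\gamma))=\begin{cases}0&\text{if }\sum_{q\in\N}\varphi_{\gamma,\eta}(q)f\big(\psi(q)/q\big)<\infty,\\[1mm]
\infty&\text{if }\sum_{q\in\N}\varphi_{\gamma,\eta}(q)f\big(\psi(q)/q\big)=\infty.\end{cases}
\]
\end{thm}

\subsection*{Remarks on the theorems and open questions}

\begin{itemize}
\item Theorems \ref{thm_ds} and \ref{thm_jarnik} cannot be deduced from their Lebesgue counterparts by mass transference, because these counterparts are false. For Theorem \ref{thm_jarnik} this is the case for every $\gamma$, by \cite{ramirez}. For Theorem \ref{thm_ds}, the counterexamples of \cite{hmp} apply to all $\gamma\neq0$ with $|\gamma-a/b|<\exp(-b^{12})$ infinitely often. A number whose convergents satisfy $b_{j+1}\asymp\exp(b_j^{13})$ has this property and lies in $\cD$. For such a shift, the inhomogeneous Duffin--Schaeffer conjecture is false for $s=1$ and true for every $0<s<1$.

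\item We prove nothing about Lebesgue measure, and we do not treat dimension functions as close to it as $t\log(1/t)$. Some lower bound as in \eqref{admissible} is needed: we show at the end of the article that for every $\gamma$, \eqref{J} fails for some $\psi$ and some $f$ with $f(t)/t\to\infty$ as $t\to0$. It would be interesting to locate the transition. The upper bound in \eqref{admissible} is needed only for the ``only if'' parts of Theorems \ref{thm_ds} and \ref{thm_jarnik}.

\item The proofs are independent of \cite{km} and \cite{openai}. Their only arithmetic inputs are the divisor bound, the estimates of Chebyshev and Mertens, and the basic properties of convergents.
\end{itemize}

Let us explain why $s<1$ is more accessible than $s=1$. For Lebesgue measure, one has to bound the overlaps of the approximating intervals up to a constant factor. For $\cH^s$, it suffices to bound an energy integral with kernel $\lVert x-y\rVert^{-s}$. Distances below $q^{-1/2}$ are expected to contribute only a proportion $q^{-(1-s)/2}$ of it, so at these distances we can afford to lose a small power of $q$. At larger distances, the points with denominator $q$ are already equidistributed.

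What remains are the pairs of points $(p+\gamma)/q$ and $(p'+\gamma)/r$ whose distance is smaller than $1/\mathrm{lcm}(q,r)$ by a power of $q$. They exist only if $\lVert h\gamma\rVert$ is small for $h=(q-r)/\gcd(q,r)$. This repulsion was exploited for non-Liouville shifts by Yu \cite{yu_ev}, Chow and Technau \cite{ct} and Hauke \cite{hauke}. We show that for every $\gamma$, all but a negligible number of these pairs would coincide exactly if $\gamma$ were replaced by $a_j/b_j$. Such coincidences split the intervals into clusters, and $\cS$ is the total cost of covering each cluster as cheaply as possible.

\section{Notation and preliminary results}

\subsection*{Notation}

We identify $[0,1)$ with $\T=\R/\Z$, and write $|E|$ for the Lebesgue measure of $E$. We put $\Z_q=\Z/q\Z$ and denote its group of units by $\Z_q^*$. The letter $\ell$ always denotes a prime, and $\tau$ is the divisor function. We use freely that $\tau(q)\ll_\varepsilon q^\varepsilon$ and $q/\varphi(q)\ll_\varepsilon q^{\varepsilon}$ for every $\varepsilon>0$.

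The Hausdorff measure $\cH^f(E)$ is the limit, as $\varepsilon\to0$, of the infimum of $\sum_if(|J_i|)$ over all countable covers of $E$ by open arcs of length at most $\varepsilon$. It vanishes if and only if $\cH^f_\infty(E)=0$. Since the content is countably subadditive, we have the Hausdorff--Cantelli Lemma:
\begin{equation}\label{cantelli}
\sum_i\cH^f_\infty(E_i)<\infty\quad\Longrightarrow\quad\cH^f\Big(\limsup_{i\to\infty}E_i\Big)=0.
\end{equation}

From now on we fix $\gamma$, an admissible $f$ with exponent $s$, and $0<\eta\leq(1-s)/4$. Implied constants may depend on these. When $q\in\cQ_j$ is given, we abbreviate $a=a_j$ and $b=b_j$, so that
\begin{equation}\label{convergent}
\gcd(a,b)=1,\qquad b\leq q^\eta,\qquad|b\gamma-a|<q^{-\eta}.
\end{equation}
A \emph{pair} $(p,q)$ consists of $q\in\N$ and $p\in\Z_q$. We set
\[
k(p,q):=\gcd(bp+a,q),\qquad\rho_q:=\psi(q)/q,\qquad w_q:=f(2\rho_q),
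\]
and let $B_{p,q}\subseteq\T$ be the open arc with centre $(p+\gamma)/q$ and radius $\rho_q$. Note that $f(\rho_q)\leq w_q\leq2f(\rho_q)$.

\subsection*{Preliminaries}

The following lemma plays the role of the divergence Borel--Cantelli Lemma. It is closely related to the energy criterion of Persson and Reeve \cite{pr} and to the content criterion of He \cite{he}. We give a direct proof.

\begin{lem}\label{lem_measure}
Let $U_1\supseteq U_2\supseteq\cdots$ be open subsets of $\T$. Let $\nu_N$ be absolutely continuous probability measures such that $\nu_N(U_N)=1$, and $\nu_N(I)\to|I|$ as $N\to\infty$ for every arc $I$. Suppose that there is a constant $C$ such that
\begin{equation}\label{second_moment}
\sum_{J\in\cJ}\frac{\nu_N(J)^2}{f(|J|)}\leq C
\end{equation}
for all $N$ and all families $\cJ$ of disjoint non-empty open arcs of length at most $t_0$. Then $G:=\bigcap_NU_N$ satisfies $\cH^f(G)=\infty$.
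\end{lem}

\begin{proof}
Suppose that $\cH^f(G)<\infty$. For any $\varepsilon>0$ we can cover $G$ by open arcs $I_i$ of length at most $\varepsilon$ with $\sum f(|I_i|)\leq\cH^f(G)+1$. Their total length is at most $(\cH^f(G)+1)\varepsilon/f(\varepsilon)$, which is less than $t_0$ if $\varepsilon$ is small. Let $J_1,J_2,\ldots$ be the connected components of $\bigcup I_i$. Since $f(t)/t$ is non-increasing, each component $J$ satisfies
\[
\sum_{I_i\subseteq J}f(|I_i|)\geq\frac{f(|J|)}{|J|}\sum_{I_i\subseteq J}|I_i|\geq f(|J|).
\]
Hence $\sum f(|J_i|)<\infty$. The compact set $F:=\T\setminus\bigcup J_i$ has positive measure and is disjoint from $G$. Let $F_0\subseteq F$ be the support of the restriction of Lebesgue measure to $F$. Then $F_0$ is compact and non-empty, and $|F\setminus F_0|=0$.

Let $I$ be an open arc that meets $F_0$, so that $\kappa:=|I\cap F|>0$. By \eqref{second_moment} and the Cauchy--Schwarz inequality, there is $i_0$ such that for all $N$,
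\[
\sum_{i>i_0}\nu_N(J_i)\leq\Big(C\sum_{i>i_0}f(|J_i|)\Big)^{1/2}<\frac\kappa2.
\]
The set $I\setminus\bigcup_{i\leq i_0}J_i$ is a finite union of arcs and points, of total length at least $\kappa$. Its $\nu_N$-measure therefore exceeds $\kappa/2$ for large $N$. For these $N$ we get $\nu_N(I\cap F\cap U_N)>0$, and absolute continuity gives $I\cap F_0\cap U_N\neq\emptyset$. As the $U_N$ are nested, this holds for all $N$.

Thus every $U_N\cap F_0$ is open and dense in $F_0$. By Baire's Theorem, $G$ meets $F_0$, which is a contradiction.
\end{proof}

We say that two pairs $(p,q)$ and $(p',r)$ belong to the same \emph{cluster} if $q$ and $r$ lie in the same range $\cQ_j$ and
\[
\frac{bp+a}{bq}\equiv\frac{bp'+a}{br}\pmod 1.
\]
This common value in $\T$ is the \emph{base point} of the cluster.

\begin{proposition}\label{prop_clusters}
Every cluster in the range $\cQ_j$ has a type $(n,c)\in\N\times\Z_b^*$ with the following properties.
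\begin{enumerate}
\item[(i)] The map $(p,q)\mapsto k=k(p,q)$ is a bijection from the cluster onto $\{k\in\N:k\equiv c\ (\mathrm{mod}\ b),\ kn\in\cQ_j\}$. We have $q=kn$, and $B_{p,q}=\xi+I_j(kn)$ modulo $1$, where $\xi$ is the base point.
\item[(ii)] For each $(n,c)$ such that the set in (i) is non-empty, exactly $\varphi(bn)/\varphi(b)$ clusters in the range $\cQ_j$ have type $(n,c)$.
\end{enumerate}
In particular, $\varphi_{\gamma,\eta}(q)=\varphi(bq)/\varphi(b)\geq\varphi(q)$.
\end{proposition}

\begin{proof}
Given $(p,q)$, put $k=k(p,q)$, $n=q/k$ and $v=(bp+a)/k$. Then $\gcd(v,n)=1$, and both $v$ and $k$ are coprime to $b$ because $kv\equiv a\pmod b$. Hence $\xi=v/(bn)$ in lowest terms. So $\xi$ determines $n$, the class $v\in\Z_{bn}^*$, and the class $c:=av^{-1}$ of $k$ modulo $b$.

Conversely, let $v\in\Z_{bn}^*$, and let $k\equiv av^{-1}\pmod b$ with $kn\in\cQ_j$. Then $p=(kv-a)/b$ is the unique class modulo $kn$ for which $(p,kn)$ has base point $v/(bn)$, and $k(p,kn)=k$. Since $(p+\gamma)/q=\xi+\theta_j/q$, this proves (i). Part (ii) follows because reduction $\Z_{bn}^*\to\Z_b^*$ is a surjective homomorphism. The last assertion is the case $n=q$, $k=1$.
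\end{proof}

A \emph{weight} is a function $\omega$ from the set of pairs to $[0,1]$ such that, for each $q$, the value $\omega(p,q)$ depends only on $\gcd(p,q)$ and $k(p,q)$. We write $\Omega(q):=\sum_{p\in\Z_q}\omega(p,q)$.

\begin{proposition}\label{prop_equi}
For every weight $\omega$, every $q\in\N$ and every arc $I$,
\[
\sum_{p:\ (p+\gamma)/q\in I}\omega(p,q)=\Omega(q)|I|+O\big(\tau(q)^4\big).
\]
\end{proposition}

\begin{proof}
For divisors $d,d'$ of $q$, the set of $p$ with $d\mid p$ and $d'\mid bp+a$ is either empty or a residue class modulo a divisor of $q$. The corresponding points $(p+\gamma)/q$ are equally spaced, so the formula holds for the indicator function of this set with error $O(1)$. By M\"obius inversion, the indicator function of the set on which $\gcd(p,q)$ and $k(p,q)$ take prescribed values is a signed sum of at most $\tau(q)^2$ such functions. There are at most $\tau(q)^2$ choices of these values.
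\end{proof}

This disposes of a degenerate case. Suppose that $\rho_q\not\to0$. By Propositions \ref{prop_clusters} and \ref{prop_equi}, there are infinitely many $q$ for which the arcs $B_{p,q}$ with $\gcd(p,q)=1$ cover $\T$, and so do those with $k(p,q)=1$. Hence $W$, $W'$ and $W_\eta$ all equal $\T$ and have infinite $\cH^f$-measure. The series in the four theorems all diverge, since each is at least $\sum\varphi(q)f(\rho_q)$; for $\cS$, consider the terms with $n\in\cQ_j$ and $c=1$. If $\rho_q\to0$, then changing finitely many values of $\psi$ affects neither the sets nor the convergence of the series. In proving the zero-infinity laws, we may therefore assume that
\begin{equation}\label{small_radii}
\rho_q\to0\qquad\text{and}\qquad\rho_q\leq1/4\quad\text{for all }q.
\end{equation}

Given a weight $\omega$, let $\mu_{p,q}$ be the measure of total mass $\omega(p,q)w_q$ that is uniformly distributed on $B_{p,q}$. It is zero if $\psi(q)=0$. We put
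\[
\mu_q:=\sum_{p\in\Z_q}\mu_{p,q},\qquad m_q:=\mu_q(\T)=\Omega(q)w_q.
\]
Since $f(t)/t$ is non-increasing, every arc $J$ satisfies
\begin{equation}\label{single}
\mu_{p,q}(J)\leq f(|J\cap B_{p,q}|)\leq f(|J|).
\end{equation}
We call $\omega$ \emph{balanced} if there is $q_0$ such that $\Omega(q)\gg\varphi(q)$ for $q\geq q_0$, and if
\begin{equation}\label{cluster_condition}
\sum_{(p,q)\in\mathcal C}\mu_{p,q}(J)\ll f(|J|)
\end{equation}
uniformly over all clusters $\mathcal C$ and arcs $J$. By \eqref{single}, condition \eqref{cluster_condition} holds whenever each cluster contains at most one pair of positive weight. For a balanced weight and $q\geq q_0$, we have
\begin{equation}\label{equi}
\mu_q(I)=m_q\big(|I|+O(q^{-1/2})\big)
\end{equation}
uniformly over all arcs $I$. This follows from Proposition \ref{prop_equi}, because $\mu_q$ is an average of translates of the measure with mass $\omega(p,q)w_q$ at each point $(p+\gamma)/q$.

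The next lemma is the main estimate of the article.

\begin{lem}\label{lem_main}
Assume \eqref{small_radii} and let $\omega$ be balanced. Let $S$ be a finite set of integers $q\geq q_0$, and put $\mu_S=\sum_{q\in S}\mu_q$ and $M=\sum_{q\in S}m_q$. Then for every family $\cJ$ of disjoint non-empty open arcs of length at most $t_0$,
\[
\sum_{J\in\cJ}\frac{\mu_S(J)^2}{f(|J|)}\ll M^2+M,
\]
where the implied constant depends neither on $S$ nor on $\cJ$.
\end{lem}

The necessity of the Diophantine condition comes from the following counterexamples.

\begin{lem}\label{lem_counter}
Let $\gamma\notin\cD$.
\begin{enumerate}
\item[(i)] There is $\psi$ with $\sum qf(\psi(q)/q)=\infty$ and $\cH^f(W(\psi,\gamma))=0$.
\item[(ii)] If $\gamma\neq0$, there is $\psi$ with $\sum\varphi(q)f(\psi(q)/q)=\infty$ and $\cH^f(W'(\psi,\gamma))=0$.
\end{enumerate}
\end{lem}

We prove these two lemmas in Sections \ref{sec_main} and \ref{sec_counter}. In the rest of this section we deduce the theorems from them. Every divergence statement will follow from the next proposition, by a suitable choice of weight.

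\begin{proposition}\label{prop_div}
Assume \eqref{small_radii} and let $\omega$ be a balanced weight with $\sum_qm_q=\infty$. Then the set of points that lie in $B_{p,q}$ for infinitely many pairs of positive weight has infinite $\cH^f$-measure.
\end{proposition}

\begin{proof}[Proof, assuming Lemma \ref{lem_main}]
For $N\geq q_0$, let $U_N$ be the union of the arcs $B_{p,q}$ with $q\geq N$ and $\omega(p,q)>0$. Choose a finite set $S$ of integers $q\geq N$ with $M\geq1$, and put $\nu_N=\mu_S/M$. By \eqref{equi}, we have $\nu_N(I)=|I|+O(N^{-1/2})$ for all arcs $I$, and Lemma \ref{lem_main} gives \eqref{second_moment}. The claim now follows from Lemma \ref{lem_measure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_shift}, assuming Lemma \ref{lem_main}]
The convergence case follows from \eqref{cantelli}. For divergence, let $\omega$ be the indicator function of the condition $k(p,q)=1$. By Proposition \ref{prop_clusters}, each cluster contains at most one such pair, and $\Omega(q)=\varphi_{\gamma,\eta}(q)\geq\varphi(q)$. Hence $\omega$ is balanced and Proposition \ref{prop_div} applies.
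\end{proof}

For Theorems \ref{thm_ds} and \ref{thm_jarnik}, the condition $k(p,q)=1$ discards too many pairs. We replace it by an upper bound on the greatest common divisor, a device that goes back to Schmidt \cite{schmidt}. Within a cluster, the values of $k(p,q)$ are distinct and congruent modulo $b$. So the condition $k(p,q)\leq b$ still selects at most one pair from each cluster.

\begin{proposition}\label{prop_small_gcd}
Let $\gamma\in\cD$, and let $P_q$ be either $\Z_q$ or $\Z_q^*$. Then for all sufficiently large $q$,
\[
\#\{p\in P_q:k(p,q)\leq b\}\gg\#P_q.
\]
\end{proposition}

\begin{proof}
Since $\gamma$ is irrational, $b\to\infty$ as $q\to\infty$. By \eqref{convergent} we have $\exp(-b^A)<q^{-\eta}$, and hence $\log q\leq b^{A+1}$ for large $q$.

Choose $p\in P_q$ uniformly at random, and let $k_\ell$ be the largest power of $\ell$ that divides $k(p,q)$. By the Chinese Remainder Theorem, the $k_\ell$ are independent. As $\gcd(a,b)=1$, the congruence $bp+a\equiv0\pmod{\ell^i}$ has at most one solution modulo $\ell^i$. Thus $\mathbb P(\ell^i\mid k_\ell)\leq1/\varphi(\ell^i)$ for all $i\geq1$. With $z=b^{1/4}$, Mertens' estimate gives
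\[
\mathbb E\sum_{\ell\leq z}\log k_\ell\leq\sum_{\ell\leq z}\frac{\ell\log\ell}{(\ell-1)^2}=\log z+O(1)\leq\frac12\log b
\]
for large $q$. By Markov's inequality, $\prod_{\ell\leq z}k_\ell\leq b$ with probability at least $1/2$.

The integer $q$ has at most $2\log q$ prime factors, so
\[
\sum_{\ell\mid q,\ \ell>z}\frac1\ell\leq\sum_{b^{1/4}<\ell\leq b^{A+1}}\frac1\ell+\frac{2\log q}{b^{A+1}}\ll1.
\]
Therefore the probability that $k_\ell=1$ for all $\ell>z$ is at least $\prod_{\ell\mid q,\,\ell>z}\big(1-\frac1{\ell-1}\big)\gg1$. The two events are independent, and together they imply $k(p,q)\leq b$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_ds} and \ref{thm_jarnik}, assuming Lemmas \ref{lem_main} and \ref{lem_counter}]
The ``only if'' parts are Lemma \ref{lem_counter}. The convergence cases of \eqref{J} and \eqref{DS} follow from \eqref{cantelli}, and for $\gamma=0$, statement \eqref{DS} is Theorem \ref{thm_shift}.

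Now let $\gamma\in\cD$. Take $P_q=\Z_q^*$ for Theorem \ref{thm_ds} and $P_q=\Z_q$ for Theorem \ref{thm_jarnik}. Let $\omega$ be the indicator function of the pairs with $p\in P_q$ and $k(p,q)\leq b$. Each cluster contains at most one such pair, and Proposition \ref{prop_small_gcd} gives $\Omega(q)\gg\#P_q\geq\varphi(q)$ for large $q$. Thus $\omega$ is balanced, and $\sum m_q$ diverges whenever $\sum\#P_q\,f(\rho_q)$ does. Proposition \ref{prop_div} completes the proof.
\end{proof}

For Theorem \ref{thm_catlin}, we have to distribute as much mass over each cluster as \eqref{cluster_condition} permits. We use the following form of Frostman's Lemma on the line.

\begin{proposition}\label{prop_frostman}
Let $K\subseteq\R$ be the union of finitely many bounded non-empty open intervals $I_i$. Then there are numbers $0\leq u_i\leq f(|I_i|)$ with $\sum_iu_i=\cH^f_\infty(K)$ such that for every bounded interval $J$,
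\[
\sum_iu_i\frac{|I_i\cap J|}{|I_i|}\leq5f(|J|).
\]
\end{proposition}

\begin{proof}
We pass to a minimal subfamily with union $K$, and put $u_i=0$ for the discarded intervals. Then no point lies in more than two of the $I_i$.

The function $\Phi(x):=\cH^f_\infty(K\cap(-\infty,x])$ satisfies $0\leq\Phi(y)-\Phi(x)\leq f(y-x)$ for $x<y$, and it is constant on every interval disjoint from $K$. Its Stieltjes measure $\nu$ is therefore carried by $K$, has total mass $\cH^f_\infty(K)$, and satisfies $\nu(J)\leq f(|J|)$ for all bounded intervals $J$. The numbers $u_i:=\nu\big(I_i\setminus\bigcup_{i'<i}I_{i'}\big)$ have the required size and sum.

We may take $J$ to be closed. The $I_i$ contained in $J$ contribute at most $\nu(J)\leq f(|J|)$. Any other $I_i$ that meets $J$ contains an endpoint of $J$, so there are at most four of them. Each contributes at most $f(|I_i|)|I_i\cap J|/|I_i|\leq f(|I_i\cap J|)\leq f(|J|)$.
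\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_catlin}, assuming Lemma \ref{lem_main}]
For a cluster $\mathcal C$, let $E_{\mathcal C}$ be the union of its arcs. By Proposition \ref{prop_clusters}, $E_{\mathcal C}$ is the image in $\T$ of a translate of $K_j(n,c)$, and $\cS$ is the sum of $\cH^f_\infty(K_j(n,c))$ over all clusters. A cluster can be infinite only if $\theta_j=0$. In that case its arcs are concentric, and their radii tend to $0$ by \eqref{small_radii}.

Suppose that $\cS<\infty$. By \eqref{cantelli}, the points that lie in infinitely many $E_{\mathcal C}$ form an $\cH^f$-null set. Any other point of $W(\psi,\gamma)$ lies in infinitely many arcs of a single cluster, and is therefore its base point. There are only countably many base points, so $\cH^f(W(\psi,\gamma))=0$.

Suppose that $\cS=\infty$. Each $K_j(n,c)$ is the union of finitely many of its defining intervals, since in the concentric case there is a largest one. Proposition \ref{prop_frostman} attaches a number $u_j(n,k)$ to each of these intervals $I_j(kn)$; for the omitted or empty intervals we set $u_j(n,k)=0$. For $q\in\cQ_j$ and $k=k(p,q)$, we define
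\[
\omega(p,q):=\frac12\Big(\mathbf 1_{[k=1]}+\frac{u_j(q/k,k)}{w_q}\Big),
\]
where the quotient is read as $0$ if $w_q=0$. This is a weight. The first term ensures that $\Omega(q)\geq\varphi(q)/2$, and the second that $\sum_qm_q\geq\cS/2=\infty$.

It remains to verify \eqref{cluster_condition}. The first term is non-zero for at most one pair in each cluster, and is covered by \eqref{single}. For the second, note that $K_j(n,c)\subseteq[-2,2]$, and that the preimage in $[-2,2]$ of an arc of length $|J|$ consists of $O(1)$ intervals of length at most $|J|$. Hence Proposition \ref{prop_frostman} gives \eqref{cluster_condition}. So $\omega$ is balanced, and Proposition \ref{prop_div} shows that $\cH^f(W(\psi,\gamma))=\infty$.
\end{proof}

\section{Proof of Lemma \ref{lem_main}}\label{sec_main}

We may assume that $\psi(q)>0$ for all $q\in S$. For finite measures $\nu,\nu'$ on $\T$ we write
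\[
\langle\nu,\nu'\rangle:=\sum_{J\in\cJ}\frac{\nu(J)\nu'(J)}{f(|J|)}.
\]
If $x,y\in J\in\cJ$, then $f(|J|)\geq\lVert x-y\rVert^s$ by \eqref{admissible}. As the arcs in $\cJ$ are disjoint, this gives
\begin{equation}\label{energy}
\langle\nu,\nu'\rangle\leq\iint\frac{\mathrm d\nu(x)\,\mathrm d\nu'(y)}{\lVert x-y\rVert^s}.
\end{equation}
On the other hand, \eqref{single} shows that for any two pairs,
\begin{equation}\label{trivial}
\langle\mu_{p,q},\mu_{p',r}\rangle\leq\sum_{J\in\cJ}\mu_{p,q}(J)\leq w_q.
\end{equation}

\subsection*{Overlap estimates for separated pairs}

We parametrise the differences between centres as in the proof of \cite[Lemma 5]{hauke}. For $r\leq q$, let
\[
g=\gcd(q,r),\qquad L=\frac{qr}{g},\qquad h=\frac{q-r}{g},\qquad\delta=\frac{1}{4q^{\eta}}.
\]
For every real $\alpha$ we have
\begin{equation}\label{difference}
\frac{p+\alpha}{q}-\frac{p'+\alpha}{r}=\frac{e(p,p')-h\alpha}{L},\qquad\text{where}\quad e(p,p'):=\frac{pr-p'q}{g}.
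\end{equation}
The map $(p,p')\mapsto e(p,p')$ is a surjective homomorphism $\Z_q\times\Z_r\to\Z_L$, so it takes each value exactly $g$ times. We call $(p,q)$ and $(p',r)$ \emph{close} if there is an integer $e\equiv e(p,p')\pmod L$ with $|e-h\gamma|<\delta$, and \emph{separated} otherwise. By \eqref{difference}, two pairs are close precisely when the centres of their arcs are at distance less than $\delta/L$.

\begin{lem}\label{lem_separated}
Let $q,r\in S$ with $r\leq q$. Then
\[
\sum_{\substack{p\in\Z_q,\ p'\in\Z_r\\ (p,q),\,(p',r)\ \mathrm{separated}}}\langle\mu_{p,q},\mu_{p',r}\rangle\ll m_qm_r.
\]
\end{lem}

\begin{proof}
Let $\sigma$ be the sum of the product measures $\mu_{p,q}\times\mu_{p',r}$ over the separated pairs. For $0<t\leq1/2$, put $P(t):=\sigma(\{(x,y):\lVert x-y\rVert\leq t\})$. If $t\geq q^{-1/2}$, then \eqref{equi} gives
\begin{equation}\label{large_scale}
P(t)\leq\int\mu_q([y-t,y+t])\,\mathrm d\mu_r(y)\ll t\,m_qm_r.
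\end{equation}

For smaller $t$ we use only that $\omega\leq1$. Let $X$ and $X'$ be independent random variables, uniformly distributed on $[-\rho_q,\rho_q]$ and $[-\rho_r,\rho_r]$ respectively. By \eqref{difference},
\[
P(t)\leq g\,w_qw_r\sum_{\substack{e\in\Z\\|e-h\gamma|\geq\delta}}\mathbb P\Big(\Big|\frac{e-h\gamma}{L}+X-X'\Big|\leq t\Big).
\]
Put $\Delta=\max\{\rho_q,\rho_r\}$. Each probability is at most $\min\{1,t/\Delta\}$, and it vanishes unless $|e-h\gamma|\leq Y:=L(t+2\Delta)$. The number of integers $e$ with $\delta\leq|e-h\gamma|\leq Y$ is at most $3Y/\delta$, since it is $0$ if $Y<\delta$ and at most $2Y+1$ otherwise. We have $(t+2\Delta)\min\{1,t/\Delta\}\leq3t$ and $gL=qr$, so
\begin{equation}\label{small_scale}
P(t)\leq\frac{9t}{\delta}\,qw_q\,rw_r\ll t\,q^{\eta}\frac{q}{\varphi(q)}\frac{r}{\varphi(r)}\,m_qm_r\ll t\,q^{2\eta}m_qm_r.
\end{equation}

By \eqref{energy} and a dyadic decomposition, the sum in the lemma is $\ll\sum_{i\geq1}2^{is}P(2^{-i})$. We use \eqref{large_scale} for $2^{i}\leq q^{1/2}$ and \eqref{small_scale} for the remaining $i$, and obtain the bound
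\[
\ll m_qm_r\big(1+q^{2\eta-(1-s)/2}\big)\ll m_qm_r,
\]
because $\eta\leq(1-s)/4$.
\end{proof}

\subsection*{Counting close pairs}

Close pairs can occur only if $\lVert h\gamma\rVert<\delta$. The next lemma shows that this inequality has few solutions apart from those produced by the convergent $a/b$. It requires no assumption on $\gamma$. It is essential that the bound has no constant term.

\begin{lem}\label{lem_bohr}
Let $q\in\N$ and $H\geq1$. The number of $(h,e)\in\Z^2$ with
\[
1\leq h\leq H,\qquad|e-h\gamma|<\delta,\qquad be\neq ah
\]
is at most $6Hq^{-\eta}$.
\end{lem}

\begin{proof}
Put $\beta=|b\gamma-a|$. For a solution $(h,e)$, the non-zero integer
\[
d:=ah-be=h(a-b\gamma)+b(h\gamma-e)
\]
satisfies $1\leq|d|\leq H\beta+1/4$ by \eqref{convergent}. If there is any solution, then $H\beta\geq3/4$ and $|d|\leq2H\beta$, so $d$ takes at most $4H\beta$ values.

Two solutions with the same $d$ differ by an integer multiple of $(b,a)$. For fixed $d$, the numbers $h\gamma-e$ are therefore distinct terms of an arithmetic progression with difference $\beta$, and there are at most $1+2\delta/\beta$ of them. In total there are at most $4H(\beta+2\delta)\leq6Hq^{-\eta}$ solutions.
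\end{proof}

\begin{lem}\label{lem_close}
Let $q\in\N$. The number of triples $(p,p',r)$ with $r\leq q$, $p\in\Z_q$ and $p'\in\Z_r$ such that $(p,q)$ and $(p',r)$ are close, but lie in different clusters, is $\ll\tau(q)q^{1-\eta/2}$.
\end{lem}

\begin{proof}
Let $q\in\cQ_j$. Close pairs with $r=q$ are equal, so we have $r<q$. We fix the divisor $g=\gcd(q,r)$ of $q$ and put $H=q/g$. Then $r=q-gh$ is determined by $h\in[1,H]$. For each $r$ there is at most one integer $e$ with $|e-h\gamma|<\delta$, and hence there are at most $g$ choices of $(p,p')$. After summing over $g$, it is therefore enough to show that $\ll Hq^{-\eta/2}$ values of $r$ occur for each $g$.

The values with $be\neq ah$ are covered by Lemma \ref{lem_bohr}. Suppose that $be=ah$. Then $b\mid h$, and \eqref{difference} with $\alpha=a/b$ gives
\[
\frac{bp+a}{bq}\equiv\frac{bp'+a}{br}\pmod1.
\]
Since the pairs lie in different clusters, we must have $r\notin\cQ_j$. As $r<q$, this means that $r^\eta<b$. If $b>q^{\eta/2}$, then the condition $b\mid h$ leaves at most $Hq^{-\eta/2}$ values of $h$. If $b\leq q^{\eta/2}$, then $r<q^{1/2}$, and the condition $g\mid r$ leaves at most $q^{1/2}/g=Hq^{-1/2}$ values of $r$.
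\end{proof}

\subsection*{Completing the proof of Lemma \ref{lem_main}}

We expand $\langle\mu_S,\mu_S\rangle$ into the non-negative terms $\langle\mu_{p,q},\mu_{p',r}\rangle$ with $q,r\in S$.

For a cluster $\mathcal C$, let $\mu_{\mathcal C}$ be the sum of the $\mu_{p,q}$ with $(p,q)\in\mathcal C$ and $q\in S$. By \eqref{cluster_condition}, the terms in which both pairs lie in the same cluster contribute
\[
\sum_{\mathcal C}\sum_{J\in\cJ}\frac{\mu_{\mathcal C}(J)^2}{f(|J|)}\ll\sum_{\mathcal C}\mu_{\mathcal C}(\T)=M.
\]
In the remaining terms we may assume that $r\leq q$, at the cost of a factor $2$. By Lemma \ref{lem_separated}, the separated pairs contribute $\ll M^2$. By \eqref{trivial} and Lemma \ref{lem_close}, the close pairs from different clusters contribute
\[
\ll\sum_{q\in S}\tau(q)q^{1-\eta/2}w_q\ll\sum_{q\in S}\varphi(q)w_q\ll M.
\]
Adding the three bounds proves Lemma \ref{lem_main}.\qed

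\section{Proof of Lemma \ref{lem_counter}}\label{sec_counter}

As in the counterexamples of \cite{ds,hmp,hl}, we use denominators for which many of the centres almost coincide. For Hausdorff measures, they have to agree to within a negative power of the denominator. To reach every $\gamma\notin\cD$, we therefore need denominators whose logarithm is bounded by a power of the denominator of the rational approximation to $\gamma$. We achieve this with smooth numbers in a dyadic interval.

\subsection*{The construction}

Let $P_q=\Z_q$ in case (i) and $P_q=\Z_q^*$ in case (ii). We claim that for all $\varepsilon\in(0,1)$ and $X\geq1$, there are a finite set $S$ of integers greater than $X$ and a radius $\rho>0$ such that
\begin{equation}\label{block}
\sum_{q\in S}\#P_q\,f(\rho)=1,\qquad\cH^f_\infty\Big(\bigcup_{q\in S}\bigcup_{p\in P_q}\Big\{x\in\T:\Big\lVert x-\frac{p+\gamma}{q}\Big\rVert<\rho\Big\}\Big)\ll\varepsilon,
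\end{equation}
with an absolute implied constant. This implies the lemma. Indeed, we apply the claim with $\varepsilon=2^{-i}$ to obtain disjoint sets $S_i$ and radii $\rho^{(i)}$, and we put $\psi(q)=q\rho^{(i)}$ for $q\in S_i$ and $\psi(q)=0$ elsewhere. Then the relevant series diverges, while the limsup set is $\cH^f$-null by \eqref{cantelli}.

To prove the claim, let $A$ be large in terms of $\varepsilon$, $X$, $\gamma$ and $f$. Since $\gamma\notin\cD$, there are integers $a$ and $b\geq2$ with
\[
|b\gamma-a|<\exp(-b^A).
\]
In this section, $a$ and $b$ denote these integers, which need not be coprime. We have $|a|\leq(|\gamma|+1)b$. In case (ii) we also have $a\neq0$, because $\gamma\neq0$ and $A$ is large. Put $y=b^{A/4}$ and $z=y^\varepsilon$. Then $y\geq2^{A/4}$ is large, and
\begin{equation}\label{parameters}
z>\max\{|a|,b\},\qquad b\log y\leq\varepsilon z.
\end{equation}

We first choose the denominators. Let $\Pi=\prod_{\ell\leq y}\ell$, so that $X<\Pi\leq4^y$. Call an integer \emph{smooth} if all its prime factors are at most $y$, and let $N(x)$ be the number of smooth integers in $(x/2,x]$. Taking odd parts shows that $N(x)$ is also the number of odd smooth integers up to $x$. Hence $N$ is non-decreasing. Moreover, $N(1)=1$ and $N(x)\leq(1+\log_2x)^y$ for $x\geq1$, so that
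\[
N\big(\Pi^{\lfloor y^2\rfloor}\big)\leq(1+2y^3)^y<2^{\lfloor y^2\rfloor}.
\]
Thus there is $Q=\Pi^i$ with $1\leq i\leq y^2$ and $N(Q)\leq2N(Q/\Pi)$. Let $S$ be the set of smooth multiples of $\Pi$ in $(Q/2,Q]$. Then $\#S=N(Q/\Pi)\geq N(Q)/2$, and Mertens' estimate shows that $T:=\sum_{q\in S}\#P_q$ satisfies
\begin{equation}\label{T}
\frac{QN(Q)}{\log y}\ll T\leq Q^2\leq16^{y^3}.
\end{equation}

Next we show that the $T$ pairs $(p,q)$ with $q\in S$ and $p\in P_q$ give only $O(\varepsilon T)$ distinct points $(bp+a)/(bq)\in\T$. Consider first the pairs with $\gcd(bp+a,q)\leq z$. Every prime $\ell\in(z,y]$ divides $q$, so none of these primes divides $bp+a$. By \eqref{parameters}, such a prime does not divide $b$, and in case (ii) it does not divide $a$ either. The condition $\ell\mid bp+a$ therefore holds for a proportion $1/\ell$ of all $p\in P_q$ in case (i), and for a proportion $1/(\ell-1)$ in case (ii). By the Chinese Remainder Theorem, the number of these pairs is at most
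\[
T\prod_{z<\ell\leq y}\Big(1-\frac1\ell\Big)\ll T\,\frac{\log z}{\log y}=\varepsilon T.
\]
For every other pair, cancelling $\gcd(bp+a,q)$ brings the point into the form $v/(bn)$, with $v\in\Z$ and a smooth integer $n\leq Q/z$. By the monotonicity of $N$, \eqref{T} and \eqref{parameters}, the number of such points of $\T$ is at most
\[
\sum_{\substack{n\leq Q/z\\n\text{ smooth}}}bn\leq b\sum_{i\geq0}\frac{Q}{2^iz}N\Big(\frac{Q}{2^iz}\Big)\leq\frac{2bQN(Q)}{z}\ll\frac{b\log y}{z}\,T\leq\varepsilon T.
\]

Finally, since $T\geq\varphi(\Pi)$ is large, we can choose $\rho\leq t_0$ with $f(\rho)=1/T$. By \eqref{admissible} and \eqref{T},
\[
\rho\geq T^{-1/s_0}\geq16^{-y^3/s_0}\geq\exp(-y^4)=\exp(-b^A).
\]
Hence $(p+\gamma)/q$ is within distance $\rho$ of $(bp+a)/(bq)$, and the union in \eqref{block} is covered by $O(\varepsilon T)$ arcs of length at most $4\rho$. As $f(4\rho)\leq4/T$, the claim follows.\qed

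\subsection*{Further remarks}

We finish by showing that the lower bound in \eqref{admissible} cannot be weakened to $f(t)/t\to\infty$ in Theorem \ref{thm_jarnik}. Let $\gamma\in\R$. By \cite{ramirez}, there is $\psi$ with $\sum\psi(q)=\infty$ and $|W(\psi,\gamma)|=0$. Choose arcs $J_i$ with $\sum|J_i|<\infty$ and $W(\psi,\gamma)\subseteq\limsup J_i$. Then choose $0<t_n\leq2^{-n}$, $n\geq1$, so small that $\sum_i\min\{|J_i|,t_n\}\leq2^{-n}$, and put
\[
f(t):=t+\sum_{n\geq1}\min\{t,t_n\}.
\]
This function is continuous, increasing and concave, and $f(t)/t\to\infty$ as $t\to0$. Since $\sum_if(|J_i|)<\infty$, we have $\cH^f(W(\psi,\gamma))=0$. On the other hand, $\sum qf(\psi(q)/q)\geq\sum\psi(q)=\infty$, so \eqref{J} fails.

\end{document}
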